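\documentclass[a4paper,11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\AVR}{AVR}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}
\title{Orbifold structure and topological stability of three-dimensional $\RCD$ spaces without boundary}
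\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a non-collapsed $\RCD(K,3)$ space without boundary is homeomorphic to an orbifold whose singular points are isolated cones over $\RP^2$. This confirms a conjecture of Mondino for spaces without boundary. We also prove that Perelman's topological stability theorem holds for non-collapsing sequences of such spaces; the corresponding statement is false in every higher dimension. Both results rest on a theorem valid in all dimensions: the ramified orientation cover of a non-orientable non-collapsed $\RCD(K,n)$ space without boundary is again an $\RCD(K,n)$ space. Its proof combines a removable singularity theorem for the Bochner inequality with an induction on the volume density.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Topological stability theorem}
Suppose that compact metric spaces converge in the Gromov-Hausdorff sense:
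\begin{equation}\label{eq:conv}
(X_i,\dist_i)\stackrel{\mathrm{GH}}{\to}(X,\dist).
\end{equation}
When all of them are Alexandrov spaces of the same dimension with a common lower curvature bound, Perelman's stability theorem says that $X_i$ is homeomorphic to $X$ for large $i$ (see \cite{Kap}). For Ricci curvature, the corresponding objects are the \textit{non-collapsed} $\RCD(K,n)$ spaces of \cite{DG18}, whose reference measure is the Hausdorff measure $\Ha^n$. The following is the non-collapsed form of the question which opens the paper \cite{HP} of Honda-Peng.
\begin{enumerate}
\item[(Q1)] If $X_i$ and $X$ in (\ref{eq:conv}) are non-collapsed $\RCD(K,n)$ spaces, is $X_i$ homeomorphic to $X$ for large $i$?
\end{enumerate}
The answer is yes when $X$ has no singular points \cite{CC1,KM}, and for smooth $X$ a Lipschitz homeomorphism with H\"older inverse is constructed in \cite{HP}. See also the recent preprint \cite{OAI} on bi-Lipschitz charts at regular points. For singular $X$ the answer is yes if $n\le2$ \cite{LS}. It is no if $n\ge4$, as the Kummer construction shows \cite{KT}.

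This leaves $n=3$. Simon-Topping \cite{ST} settled the case of smooth $X_i$, and Bru\`e-Pigati-Semola \cite{BPS} settled the case where the $X_i$ are topological manifolds. It is also proved in \cite{BPS} that a non-collapsed $\RCD(K,3)$ space is a manifold exactly when the cross-sections of all its tangent cones are spheres. The cone over $\RP^2$ shows that this condition can fail even when there is no boundary. So (Q1) is tied to a second question.
\begin{enumerate}
\item[(Q2)] Is every non-collapsed $\RCD(K,3)$ space homeomorphic to an orbifold?
\end{enumerate}
A positive answer was conjectured by Mondino (see \cite{BPS}). The difficulty is that points with cross-section $\RP^2$ might accumulate, or might merge and disappear in a limit.

We answer both questions for spaces without boundary, that is, for spaces in which no tangent cone is a Euclidean half-space. Spaces with boundary are not treated in this paper.

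\begin{theorem}\label{thm:three}
Let $K\in\R$.
\begin{enumerate}
\item Let $(X,\dist,\Ha^3)$ be an $\RCD(K,3)$ space without boundary. There is a closed discrete set $\A\subset X$ such that $X\setminus\A$ is a topological $3$-manifold and every point of $\A$ has a neighborhood homeomorphic to $\R^3/\{\pm1\}$. A point belongs to $\A$ if and only if one, equivalently every, tangent cone at that point has cross-section homeomorphic to $\RP^2$.
\item In (\ref{eq:conv}), let $(X_i,\dist_i,\Ha^3)$ be $\RCD(K,3)$ spaces without boundary such that $\inf_i\Ha^3(X_i)>0$. Then for large $i$ there are homeomorphisms $F_i:X_i\to X$ which are $\epsilon_i$-Gromov-Hausdorff approximations, with $\epsilon_i\to0$.
\end{enumerate}
\end{theorem}

\subsection{Results}
We call a non-collapsed $\RCD(K,n)$ space without boundary \textit{admissible}. In such a space $X$, the points of almost maximal volume density form a connected dense open set $\Reg$, which is a topological manifold. Following Brena-Bru\`e-Pigati \cite{BBP}, we say that an open set $U\subset X$ is \textit{orientable} if $U\cap\Reg$ is orientable. Put
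\begin{equation}
\rho(x):=\sup\{r\ge0: B(x,r)\text{ is orientable}\}\in[0,\infty],\qquad \A:=\{\rho=0\}.
\end{equation}
If $X$ is not orientable, its \textit{ramified orientation cover} $(\hat X,\hat\dist)$ is the completion of the orientation double cover of $\Reg$ in its length metric.

Our main result in general dimension is the following.

\begin{theorem}\label{thm:cover}
Let $n\ge3$ and let $X$ be an admissible $\RCD(K,n)$ space.
\begin{enumerate}
\item If $X$ is not orientable, then $(\hat X,\hat\dist,\Ha^n)$ is an orientable admissible $\RCD(K,n)$ space.
\item Let $(X_i,x_i)\to(X,x)$ be a non-collapsing pointed Gromov-Hausdorff convergent sequence of admissible $\RCD(K,n)$ spaces. Then $\rho(x_i)\to\rho(x)$ in $[0,\infty]$. If $X$ is not orientable, then $\hat X_i$ converges to $\hat X$, together with the deck involutions and the projections.
\item For every compact $Q\subset X$ and every $\eta>0$,
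\begin{equation}\label{eq:size}
\Ha^n(Q\cap\{\rho<r\})=O(r^{3-\eta})\qquad(r\to0^+).
\end{equation}
A point lies in $\A$ if and only if one, equivalently every, tangent cone at that point is non-orientable. The Hausdorff dimension of $\A$ is at most $n-3$.
\end{enumerate}
\end{theorem}

We add three comments.
\begin{itemize}
\item Orientability under lower Ricci bounds was first studied by Honda \cite{H17}. The space $\hat X$ was introduced in the $\RCD$ setting in \cite{BBP}. That paper shows that orientability passes to non-collapsed limits, and proves the stability of non-orientability for sequences of smooth manifolds. For Alexandrov spaces the curvature bound on $\hat X$ is due to Harvey-Searle \cite{HS}; see also \cite{GG,DGGM} in dimension three. To our knowledge, (1) and the inequality $\liminf\rho(x_i)\ge\rho(x)$ were open for general $\RCD$ spaces, already for $n=3$.
\item Part (1) is special to the orientation cover. If $X$ is the product of $\R^{n-2}$ with a flat cone of angle $3\pi/2$, then $\Reg$ has a connected double cover whose completion has cone angle $3\pi$ and satisfies no lower Ricci bound.
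\item The example $\R^{n-3}\times(\R^3/\{\pm1\})$ shows that the codimension in (3) is optimal.
\end{itemize}

We also obtain the following global statements. For topological manifolds, (1) and (2) follow from \cite{BPS}. For Alexandrov spaces, (3) is proved in \cite{DGGM}. For smooth limits, (4) is contained in \cite{BPS}, and it fails in dimension five by \cite{CN}.

\begin{corollary}\label{cor:global}
\begin{enumerate}
\item Given $K\in\R$ and $D,v>0$, admissible $\RCD(K,3)$ spaces of diameter at most $D$ and volume at least $v$ have finitely many homeomorphism types.
\item An admissible $\RCD(0,3)$ space with Euclidean volume growth is homeomorphic to $\R^3$ or to $\R^3/\{\pm1\}$.
\item An admissible $\RCD(2,3)$ space is homeomorphic to a spherical space form or to the suspension of $\RP^2$.
\item All tangent cones at a given point of an admissible $\RCD(K,4)$ space have homeomorphic cross-sections.
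\end{enumerate}
\end{corollary}

\subsection{Strategy of proof and organization of the paper}
The cover $\hat X$ is locally isometric to $X$ away from $\A$. We first show that (\ref{eq:size}) is enough to extend the Bochner inequality across the branch set. By quantitative stratification, (\ref{eq:size}) would follow if every ball close to $\R^{n-2}\times C(\Sp^1)$ were orientable near its center. However, the natural proof of this last statement uses the curvature bound on $\hat X$.

We break this circle as follows. Non-orientability which disappears in a limit must be visible at some intermediate scale. There it produces a non-orientable $\RCD(0,n)$ space $Y$ with an orientable asymptotic cone. Among all such spaces we choose one with the largest asymptotic volume ratio. Since $Y$ is not a cone, the density at each of its points is strictly larger than this ratio. By maximality, no further loss of non-orientability can take place at small scales of $Y$. Hence $Y$ satisfies (\ref{eq:size}), and $\hat Y$ is an $\RCD(0,n)$ space. A blow-down of $\hat Y$ is then disconnected by a set of codimension two, which is impossible.

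In dimension three, the recognition theorem of \cite{BPS} now shows that $\hat X$ is a manifold. Theorem \ref{thm:three} is deduced from this and from classical results on involutions of $3$-manifolds.

Section \ref{sec:pre} collects the known results that we use. Section \ref{sec:bochner} contains the analytic part, and Section \ref{sec:radius} the analysis of intermediate scales. Theorem \ref{thm:cover} is proved in Section \ref{sec:proof}. Theorem \ref{thm:three} and Corollary \ref{cor:global} are proved in Section \ref{sec:three}.

\section{Preliminaries}\label{sec:pre}
We use the following conventions.
\begin{itemize}
\item Balls are open, integrals are taken with respect to $\Ha^n$, and constants $C$ may change from line to line.
\item $\V(x,r)$ is the ratio of $\Ha^n(B(x,r))$ to the volume of an $r$-ball in the $n$-dimensional simply connected space form of Ricci curvature $\min\{K,0\}$. It is non-increasing in $r$. The density $\Theta(x):=\lim_{r\to0}\V(x,r)\in(0,1]$ is lower semicontinuous. For $K=0$ we put $\AVR(X):=\lim_{r\to\infty}\V(x,r)$.
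\item $(X_i,x_i)\to(X,x)$ denotes pointed Gromov-Hausdorff convergence of admissible spaces of dimension $n$, with a common lower Ricci bound and with $\inf_i\Ha^n(B(x_i,1))>0$. It is realized in a common metric space. Maps from a subset of $X$ to $X_i$ \textit{converge to the identity} if they do so uniformly in that space.
\item A set is \textit{negligible} if it is closed and $\Ha^{n-1}$-null.
\end{itemize}

\subsection{Structure of admissible spaces}
\begin{enumerate}
\item[(P1)] A sequence of pointed admissible $\RCD(K,n)$ spaces with $\inf_i\Ha^n(B(x_i,1))>0$ has a convergent subsequence. The volumes of balls converge \cite{DG18}, and the limit is admissible \cite{BNS}.

\item[(P2)] Let $n\ge3$. Tangent cones, and asymptotic cones when $K=0$ and $\AVR>0$, are admissible $\RCD(0,n)$ metric cones. The cross-section of such a cone is an admissible $\RCD(n-2,n-1)$ space of diameter at most $\pi$. If $K=0$ and $\Theta(x)=\AVR(X)$, then $X$ is a cone with vertex $x$. See \cite{DG16,DG18,Ket}.

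\item[(P3)] The set of points at which no tangent cone splits off $\R^{k+1}$ has Hausdorff dimension at most $k$ \cite{DG18}. Thus $\{\Theta<1\}$ has dimension at most $n-2$ in an admissible space. If $E$ is negligible, then any $p,q\notin E$ are joined in $X\setminus E$ by curves of length arbitrarily close to $\dist(p,q)$ (\cite{CC2}, \cite[Appendix A]{KM}).

\item[(P4)] Let $(X_i,x_i)\to(X,x)$, and let $M\subset X$, $M_i\subset X_i$ be topological $n$-manifolds with negligible complements. Suppose that each point of $M$ has a neighborhood which admits open embeddings into $M_i$ converging to the identity. Then each open $U\Subset M$ admits such embeddings $\varphi_i$. If uniformly bounded sets $Q_i\subset X_i$ accumulate only on a compact subset of $U$, then $Q_i\subset\varphi_i(U)$ for large $i$. This is the local gluing theorem, \cite[Lemma 4.8 and Theorem 4.11]{Kap}.

\item[(P5)] There is $\delta=\delta(n)>0$ such that
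\[
\Reg=\Reg(X):=\{\Theta>1-3\delta\}
\]
is a topological $n$-manifold, and the hypothesis of (P4) holds for $M=\Reg(X)$ and $M_i=\Reg(X_i)$. This is the Reifenberg theorem \cite{CC1,KM}. The local embeddings can be taken to be $u_i^{-1}\circ u$, where $u_i\to u$ are harmonic splitting maps; these are charts by \cite{CJN,BNS,HP}.

\item[(P6)] Let $S_{\eta,r}$ be the set of $z\in X$ such that for no $s\in[r,1]$ is $B(z,s)$ within Gromov-Hausdorff distance $\eta s$ of the $s$-ball about the vertex of a metric cone $\R^{n-2}\times C(W)$. Then $\Ha^n(Q\cap S_{\eta,r})=O(r^{3-\eta})$ for each compact $Q$ and each $\eta>0$ \cite{ABS}.
\end{enumerate}

\subsection{Analytic tools}
In (A1)--(A3), $X$ is a non-collapsed $\RCD(K,n)$ space. We call a function \textit{good} if it is non-negative, Lipschitz, compactly supported, and belongs to $D(\Delta)$ with bounded Laplacian.
\begin{enumerate}
\item[(A1)] For compact $E$ and $0<r\le1$ there is a good function $\zeta\le1$, equal to $1$ near $E$ and to $0$ at distance at least $2r$ from $E$, such that $r|\nabla\zeta|+r^2|\Delta\zeta|\le C(K,n)$. Indeed, take $\zeta=1-\prod_j(1-\zeta_j)$, where $\zeta_j$ are the cut-off functions of \cite[Lemma 3.1]{MN} centered on a maximal $r$-separated subset of $E$.

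\item[(A2)] If $|f|+|\Delta f|\le L$ on $B(x,r)$ with $r\le1$, then $|\nabla f|\le C(K,n)L/r$ on $B(x,r/2)$ \cite{Jiang}. A Sobolev function with $|\nabla f|\le L$ on an open set is locally $L$-Lipschitz there \cite{GV}. By \cite{JLZ}, the kernel of the heat semigroup $P_t$ satisfies, for $t\le1$,
\[
p_t(x,y)+\sqrt t\,|\nabla_yp_t(x,y)|\le\frac{C(K,n)}{\Ha^n(B(x,\sqrt t))}\exp\Big(-\frac{\dist(x,y)^2}{5t}\Big).
\]

\item[(A3)] Let $f$ be locally Lipschitz on an open set, with $\Delta f\in H^{1,2}_{\mathrm{loc}}$. Then on this set $|\nabla f|^2\in H^{1,2}_{\mathrm{loc}}$, $\nabla|\nabla f|^2=2\Hess f(\nabla f,\cdot)$, and weakly
\begin{equation}\label{eq:bochner}
\tfrac12\Delta|\nabla f|^2\ge|\Hess f|^2+\langle\nabla f,\nabla\Delta f\rangle+K|\nabla f|^2 .
\end{equation}
This is proved in \cite{Gigli} for test functions, and is localized by multiplying $f$ by a test cut-off function. The tangent module has dimension $n$, and $\operatorname{tr}\Hess f=\Delta f$ \cite{Han,DG18}.

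\item[(A4)] A complete separable metric measure space with full support and at most exponential volume growth is $\RCD(K,n)$ if the following hold \cite{EKS,AMS,CM,Li}. It is infinitesimally Hilbertian; Sobolev functions with $|\nabla f|\le1$ have $1$-Lipschitz representatives; and
\begin{equation}\label{eq:BE}
\frac12\int|\nabla f|^2\Delta\phi\ge\int\phi\Big(\frac{(\Delta f)^2}{n}+\langle\nabla f,\nabla\Delta f\rangle+K|\nabla f|^2\Big)
\end{equation}
for all $f,\phi\in D(\Delta)$ with $\Delta f\in H^{1,2}$, $\phi\ge0$ and $\phi,\Delta\phi\in L^\infty$.
\end{enumerate}

\subsection{The orientation cover}
The facts in this subsection are essentially contained in \cite{BBP}. We include the short proofs.

A loop in $\Reg$ is \textit{reversing} if it reverses orientation. By (P3), a loop in $\Reg$ can be uniformly approximated by loops which avoid a given negligible set, and sufficiently close loops in a manifold are homotopic. Hence the orientability of $X$ can be tested on any $n$-manifold in $X$ with negligible complement. In particular, it has its usual meaning when $X$ is a manifold, and a cone as in (P2) is orientable if and only if its cross-section is.

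Let $X$ be non-orientable, and let $\tilde\Reg$ be the orientation cover of $\Reg$. The projection and the deck transformation extend to a map $\pi:\hat X\to X$ and an isometric involution $\iota$ of $\hat X$. By (P3) and path lifting, $\pi$ is onto and
\begin{equation}\label{eq:quotient}
\dist(\pi a,\pi b)=\min\{\hat\dist(a,b),\hat\dist(a,\iota b)\}.
\end{equation}
Thus $\pi^{-1}(B(x,r))=B(\hat x,r)\cup B(\iota\hat x,r)$, where $\hat x$ denotes any lift of $x$. It follows that $\hat X$ is proper and geodesic, and that preimages of negligible sets are negligible.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $X$ is non-orientable, then $\rho(x)=\frac12\hat\dist(\hat x,\iota\hat x)$. In particular $\rho$ is finite and $1$-Lipschitz, and $\hat\A:=\pi^{-1}(\A)$ is the fixed point set of $\iota$. The map $\pi$ is an isometry from $B(\hat x,\rho(x)/2)$ onto $B(x,\rho(x)/2)$.
\item If $(X_i,x_i)\to(X,x)$, then $\rho(x)\ge\limsup_i\rho(x_i)$. In particular, limits of orientable spaces are orientable.
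\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\ell=\frac12\hat\dist(\hat x,\iota\hat x)$. The balls $B(\hat x,\ell)$ and $B(\iota\hat x,\ell)$ are disjoint and exchanged by $\iota$, so $B(x,\ell)$ is orientable. Let $r>\ell$ and choose $a\in\tilde\Reg$ close to $\hat x$. An almost shortest curve in $\tilde\Reg$ from $a$ to $\iota a$ projects to a reversing loop in $B(x,r)$. Hence $\rho(x)=\ell$. The last assertion follows from (\ref{eq:quotient}).

(2) The embeddings given by (P4) and (P5) carry a reversing loop in $B(x,r)$ to a reversing loop in $B(x_i,r)$ for large $i$.
\end{proof}

\section{The Bochner inequality across the branch set}\label{sec:bochner}
In Subsections \ref{sub:grad} and \ref{sub:rcd} we fix:
\begin{itemize}
\item a non-orientable admissible $\RCD(K,n)$ space $X$, with $n\ge3$;
\item a number $\eta\in(0,1/n)$ for which (\ref{eq:size}) is assumed to hold for every compact $Q\subset X$.
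\end{itemize}
The scheme of proving a gradient bound and then cutting off a small set comes from the study of spaces with a smooth regular part \cite{H18,DWWW,AS}. In particular, the refined Kato inequality is used for this purpose in \cite{DWWW}.

The set $\hat\A$ is null, and its complement is locally isometric to $X$. By locality of the Sobolev calculus, $(\hat X,\hat\dist,\Ha^n)$ is infinitesimally Hilbertian, and (A3) holds on $\hat X\setminus\hat\A$. Lemma \ref{lem:basic} and (A2) give
\begin{equation}\label{eq:rough}
|\nabla h|\le\frac{C}{\min\{1,\rho\circ\pi\}}\qquad\text{if $h\in D(\Delta)$ and $h,\Delta h\in L^\infty(\hat X)$.}
\end{equation}
Given a compact $Q\subset X$ and a small $r>0$, let $\chi_r=1-\zeta$, where $\zeta$ is given by (A1) for $E=Q\cap\{\rho\le r\}$. Then $\chi_r\to1$ almost everywhere as $r\to0$. Within $Q$, the derivatives of $\chi_r$ vanish outside
\begin{equation}\label{eq:shell}
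E_r:=Q\cap\{r\le\rho\le3r\},\qquad\text{and}\quad\Ha^n(E_r)=O(r^{3-\eta}).
\end{equation}

\subsection{Gradient bound}\label{sub:grad}
\begin{lemma}\label{lem:gradient}
Let $f$ and $g:=\Delta f$ belong to $D(\Delta)$ on $\hat X$. If $f$, $g$ and $\Delta g$ are bounded, then $|\nabla f|\in L^\infty(\hat X)$.
\end{lemma}
\begin{proof}
\textit{Step 1: a subsolution away from $\A$.}
Let $H$ be a symmetric $n\times n$ matrix with trace $\tau$, and let $e$ be a unit vector. In an orthonormal basis starting with $e$,
\begin{equation}\label{eq:kato}
|H|^2\ge H_{11}^2+2\sum_{j>1}H_{1j}^2+\frac{(\tau-H_{11})^2}{n-1}\ge\Big(1+\frac1n\Big)|He|^2-\tau^2 .
\end{equation}
The second inequality uses $H_{11}^2\le n\tau^2+\frac n{n-1}(\tau-H_{11})^2$.

Put $q=1-1/n$, $u=1+|\nabla f|^2$ and $w=u^{q/2}$. On $\hat X\setminus\hat\A$, the chain rule, (\ref{eq:bochner}) and (\ref{eq:kato}) give, weakly,
\begin{align*}
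\Delta w&\ge qu^{q/2-1}\Big(|\Hess f|^2-(2-q)\frac{|\Hess f(\nabla f,\cdot)|^2}{u}+\langle\nabla f,\nabla g\rangle+K|\nabla f|^2\Big)\\
&\ge-\big(g^2+|\nabla g|+|K|w\big)=:-G .
\end{align*}
Let $\bar w,\bar G\in L^2_{\mathrm{loc}}(X)$ be obtained by summing $w,G$ over the fibers of $\pi$. Then $\Delta\bar w\ge-\bar G$ weakly on $X\setminus\A$.

\textit{Step 2: removing $\A$.}
Let $\psi$ be a good function on $X$, with support $Q$. We test the last inequality with $\chi_r\psi$. By (\ref{eq:rough}) we have $\bar w\le Cr^{-q}$ on $E_r$. So the terms containing a derivative of $\chi_r$ are bounded by
\[
Cr^{-2}r^{-q}\Ha^n(E_r)=O(r^{1/n-\eta}),
\]
which tends to $0$. Consequently
\begin{equation}\label{eq:veryweak}
\int_X\bar w\,\Delta\psi\ge-\int_X\bar G\psi\qquad\text{for every good $\psi$ on $X$.}
\end{equation}

\textit{Step 3: the bound.}
In this step the constants depend only on $K$, $n$ and the $L^\infty$-norms of $f,g,\Delta g$. We apply the Caccioppoli inequality to $f$ and $g$ on $\hat X$, using Lipschitz cut-off functions pulled back from $X$. It gives
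\[
\int_{\pi^{-1}(B(y,s))}\big(|\nabla f|^2+|\nabla g|^2\big)\le Cs^{-2}\Ha^n(B(y,s)),\qquad y\in X,\quad 0<s\le1 .
\]
Since $w\le1+|\nabla f|$, the average of $\bar w+\bar G$ over $B(y,s)$ is at most $C/s$.

Fix $z\in X$, and let $\zeta$ be given by (A1) for $E=\overline B(z,2)$ and $r=1$. The bound on the averages, the Gaussian estimate and volume doubling yield
\[
P_t\big(\zeta(\bar w+\bar G)\big)\le Ct^{-1/2},\qquad 0<t\le1 .
\]
Let $\phi$ be a good function supported in $B(z,1)$, with $\int\phi=1$. Outside $B(z,2)$ we have $P_t\phi+|\nabla P_t\phi|\le C/\Ha^n(B(z,1))$ for $t\le1$, by (A2). The function $\zeta P_t\phi$ is good, so (\ref{eq:veryweak}) gives
\begin{align*}
\frac{d}{dt}\int\bar w\zeta P_t\phi
&=\int\bar w\,\Delta(\zeta P_t\phi)-\int\bar w\big(2\langle\nabla\zeta,\nabla P_t\phi\rangle+P_t\phi\,\Delta\zeta\big)\\
&\ge-\int\phi\,P_t(\zeta\bar G)-C\ge-Ct^{-1/2}.
\end{align*}
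Integrating over $(0,1)$, we obtain $\int\bar w\phi\le\int\phi P_1(\zeta\bar w)+C\le C$. Letting $\phi$ concentrate at a Lebesgue point shows that $\bar w\le C$ almost everywhere on $B(z,1)$. Since $C$ is independent of $z$, the lemma follows.
\end{proof}

\subsection{The curvature-dimension condition}\label{sub:rcd}
\begin{proposition}\label{prop:rcd}
Under the standing assumptions of this section, $(\hat X,\hat\dist,\Ha^n)$ is an orientable admissible $\RCD(K,n)$ space.
\end{proposition}
\begin{proof}
We verify (A4). The volume of $B(\hat x,r)$ is at most twice that of $B(x,r)$. A Sobolev function with $|\nabla f|\le1$ is locally $1$-Lipschitz on $\tilde\Reg$ by (A2). As $\hat X$ is the completion of the length space $\tilde\Reg$, it has a $1$-Lipschitz representative on $\hat X$.

It remains to prove (\ref{eq:BE}). Fix $\phi$ as in (A4). Both sides are continuous in $f$ for the norm $\|f\|_{H^{1,2}}+\|\Delta f\|_{H^{1,2}}$. The functions
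\[
f=\int_0^\infty\kappa(t)\,e^{t\Delta}f_0\,dt,\qquad f_0\in L^2\cap L^\infty(\hat X),\quad\kappa\in C_c^\infty(0,\infty),
\]
are dense for this norm, and all their iterated Laplacians belong to $L^2\cap L^\infty$. So we may assume that $f$ has this form. Then $|\nabla f|$ is bounded, by Lemma \ref{lem:gradient}.

Let $\zeta_R$ be given by (A1) for $E=\overline B(x,R)$ and $r=1$, and let $Q$ be its support. We regard $\zeta_R$ and $\chi_r$ also as functions on $\hat X$. The product $\phi\zeta_R\chi_r$ is good and is supported in $\hat X\setminus\hat\A$. Since $|\Hess f|^2\ge(\Delta f)^2/n$ there, (\ref{eq:bochner}) shows that (\ref{eq:BE}) holds with this product in place of $\phi$.

By (\ref{eq:rough}) applied to $\phi$ and by (\ref{eq:shell}), the terms containing a derivative of $\chi_r$ are $O(r^{-2}r^{3-\eta})$. They vanish as $r\to0$. The remaining terms containing a derivative of $\zeta_R$ are bounded by
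\[
C\int_{\hat X\setminus\pi^{-1}(B(x,R))}\big(|\nabla f|\,|\nabla\phi|+|\nabla f|^2\big),
\]
with $C$ independent of $R$. They vanish as $R\to\infty$. This proves (\ref{eq:BE}).

The boundary of $\hat X$ is contained in the negligible set $\hat\A$. It is therefore empty, because a non-empty boundary has positive $\Ha^{n-1}$-measure \cite{BNS}. Finally, $\tilde\Reg$ is an orientable manifold with negligible complement, so $\hat X$ is orientable.
\end{proof}

\subsection{Limits of covers}
For smooth sequences the next argument appears in \cite{BBP}.

\begin{proposition}\label{prop:limit}
Let $(X_i,x_i)\to(X,x)$ with $\sup_i\rho(x_i)<\infty$. Assume that every $\hat X_i$ is an admissible $\RCD(K,n)$ space. Then $X$ is non-orientable, and $(\hat X_i,\hat x_i,\iota_i,\pi_i)$ converges to $(\hat X,\hat x,\iota,\pi)$. In particular $\rho(x_i)\to\rho(x)$.
\end{proposition}
\begin{proof}
It suffices to identify all subsequential limits. By (P1) and the Arzel\`a-Ascoli theorem, we may assume that $\hat X_i$ converges to an admissible space $W$, that $\iota_i$ converges to an isometry $\iota$ with $\iota^2=\mathrm{id}$, and that $\pi_i$ converges to a surjection $\pi:W\to X$ satisfying (\ref{eq:quotient}).

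Let $z_i\to z\in\Reg(X)$. Applying (P4) and (P5) to a coordinate neighborhood of $z$, we get $\liminf_i\rho(z_i)>0$. Hence $\iota$ acts freely on $W':=\pi^{-1}(\Reg(X))$, and $W'\to\Reg(X)$ is a locally isometric double cover.

Let $\gamma$ be a loop in $\Reg(X)$, and let $\varphi_i$ be the embeddings of a neighborhood of $\gamma$ given by (P4). Along $\varphi_i\circ\gamma$ the function $\rho$ has a positive lower bound independent of large $i$. So the lifts of these loops to $\hat X_i$ subconverge to a lift of $\gamma$, which is closed exactly when they are closed for large $i$. Since $\varphi_i$ is an open embedding, this happens exactly when $\gamma$ is not reversing. Thus $W'$ is the orientation cover of $\Reg(X)$.

The set $W\setminus W'$ is negligible. By (P3) in $W$, the set $W'$ is connected, and $W$ is the completion of $W'$ in its length metric. Therefore $X$ is non-orientable and $W=\hat X$.
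\end{proof}

\section{Orientability at intermediate scales}\label{sec:radius}
In this section we fix $n\ge3$ and make the following assumption:
\begin{itemize}
\item[$(*)_n$] a non-collapsed limit of non-orientable admissible $\RCD(n-2,n-1)$ spaces is non-orientable.
\end{itemize}
It will be supplied by induction in Section \ref{sec:proof}.

\begin{definition}[Exceptional space]
An admissible $\RCD(0,n)$ space with $\AVR>0$ is \textit{exceptional} if it is non-orientable and has an orientable asymptotic cone.
\end{definition}

\subsection{Loss of non-orientability}
\begin{proposition}\label{prop:loss}
Let $v>0$, and assume that no exceptional space has $\AVR\ge v$. Let $(X_i,x_i)\to(X,x)$, where $X_i$ is $\RCD(K_i,n)$ with $0\ge K_i\to0$. If $X$ is orientable and $\AVR(X)\ge v$, then $\rho(x_i)\to\infty$.
\end{proposition}
\begin{proof}
Fix a metric inducing the pointed Gromov-Hausdorff topology. Let $\mathcal M$ be the set of pointed admissible $\RCD(0,n)$ spaces with $\AVR\ge v$. It is compact by (P1). Let $\mathcal O\subset\mathcal M$ consist of the orientable spaces, and let $\mathcal N\subset\mathcal M$ consist of the non-orientable cones pointed at a vertex. The set $\mathcal O$ is compact by Lemma \ref{lem:basic}. The set $\mathcal N$ is compact by (P2) and $(*)_n$. Hence there is $\tau>0$ such that every element of $\mathcal N$ has distance greater than $\tau$ from $\mathcal O$.

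\textit{Step 1: all blow-ups are orientable.}
Let $\dist_i(x_i,z_i)$ be bounded and let $r_i\in(0,1]$. We claim that every subsequential limit of $(X_i,r_i^{-1}\dist_i,z_i)$ lies in $\mathcal O$.

Every such limit lies in $\mathcal M$, because $\V(z_i,Rr_i)\ge\V(z_i,R)\ge v-o(1)$ for each fixed $R$. Let $D_i(r)$ be the distance from $(X_i,r^{-1}\dist_i,z_i)$ to $\mathcal O$. It is continuous in $r$, and it tends to $0$ uniformly on compact subsets of $(0,1]$.

If the claim fails, then along a subsequence $D_i(r_i)\ge\tau'$ for some $\tau'\in(0,\tau)$. Let $s_i$ be the largest $r\le1$ with $D_i(r)\ge\tau'$. Then $s_i\to0$. A subsequential limit $(Y,y)$ of $(X_i,s_i^{-1}\dist_i,z_i)$ lies in $\mathcal M\setminus\mathcal O$. For each $R>1$, the space $(Y,R^{-1}\dist_Y,y)$ is within $\tau'$ of $\mathcal O$, by the choice of $s_i$. So the asymptotic cones of $Y$ do not belong to $\mathcal N$, and they are orientable. Thus $Y$ is exceptional with $\AVR(Y)\ge v$, contrary to our assumption.

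\textit{Step 2: the thick parts.}
With $\delta$ as in (P5), define subsets of $X_i$ by
\[
T_s:=\{z:\V(z,s)\ge1-\delta\},\qquad T'_s:=\{z:\V(z,s)\ge1-2\delta\}.
\]
They increase as $s$ decreases, and $T_s\subset T'_s\subset\Reg(X_i)$. Fix $R\ge1$. We claim that there are constants $0<c\le\sigma\le1$ such that the following hold for all large $i$, all $z\in B(x_i,R+2)$ and all $r\in(0,1]$:
\begin{enumerate}
\item[(a)] $B(z,r)$ meets $T_{\sigma r}$;
\item[(b)] any two points of $T_{\sigma r/2}\cap B(z,4r)$ are joined by a curve in $T'_{cr}\cap B(z,20r)$;
\item[(c)] $T'_{cr/2}\cap B(z,30r)$ contains no reversing loop.
\end{enumerate}
We choose $\sigma$ for (a), then $c$ for (b), and then prove (c). In each case we argue by contradiction, rescale a sequence of counterexamples so that $r=1$, and pass to a limit $(Y,y)$. By Step 1, $Y$ is orientable.

For (a), the ball $B(y,1)$ contains a point of density $1$. At this point $\V(\cdot,s)>1-\delta$ for some $s>0$. By volume convergence, nearby points of the approximating spaces lie in $T_s$. This excludes counterexamples with $\sigma\to0$.

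For (b), the two limit points have density at least $1-\delta$. By (P3) they are joined by a curve of length at most $9$ in the open set $\{\Theta>1-2\delta\}$. By compactness there is $s>0$ with $\V(\cdot,s)>1-2\delta$ along this curve. Approximating it by piecewise geodesics gives curves in $T'_s$ joining the original points. This excludes counterexamples with $c\to0$.

For (c), the sets in question accumulate only on $\overline B(y,30)\cap\{\V(\cdot,c/2)\ge1-2\delta\}$, which is a compact subset of $\Reg(Y)$. By (P4) and (P5), they eventually lie in the image of an orientable manifold under an open embedding. This proves (c).

The last argument, applied to $X_i\to X$ itself, also shows that for large $i$
\begin{equation}\label{eq:top}
T'_c\cap B(x_i,R+22)\ \text{ contains no reversing loop.}
\end{equation}

\textit{Step 3: moving a loop to the unit scale.}
Fix $i$ for which (a), (b), (c) and (\ref{eq:top}) hold. An \textit{$r$-loop} is a loop consisting of finitely many arcs $\gamma_j$ from $p_j$ to $p_{j+1}$, indexed cyclically, with
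\[
p_j\in T_{\sigma r},\qquad \dist_i(p_j,p_{j+1})<4r,\qquad\gamma_j\subset T'_{cr}\cap B(p_j,20r).
\]
Suppose that $B(x_i,R)$ contains a reversing loop. We may move it into $\{\Theta>1-\delta\}$, and then it lies in $T_s$ for some $s>0$. After subdivision it is a $2^{-k}$-loop, for any $k\ge1$ with $2^{-k}\le s$.

Now let a reversing $(r/2)$-loop be given, with $r\le1$. By (a), choose $p'_j\in T_{\sigma r}\cap B(p_j,r)$. Then $\dist_i(p_j',p'_{j+1})<4r$. By (b), there are curves $\gamma_j'$ from $p'_j$ to $p'_{j+1}$ and $\beta_j$ from $p_j$ to $p'_j$, both in $T'_{cr}\cap B(p'_j,20r)$. The loop formed by $\gamma_j$, $\beta_{j+1}$ and the reverses of $\gamma'_j$ and $\beta_j$ lies in $T'_{cr/2}\cap B(p_j',30r)$. By (c) it is not reversing. Hence the arcs $\gamma'_j$ form a reversing $r$-loop.

We apply this construction for $r=2^{-k+1},\ldots,1$. The vertices move by less than $2$ in total, so they stay in $B(x_i,R+2)$ and every step is allowed. The resulting reversing $1$-loop contradicts (\ref{eq:top}). Therefore $\rho(x_i)\ge R$ for all large $i$.
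\end{proof}

\subsection{Volume estimate}
\begin{corollary}\label{cor:size}
Let $v>0$, and assume that no exceptional space has $\AVR\ge v$. Let $Q$ be a compact subset of an admissible $\RCD(K,n)$ space $X$, with $\Theta>v$ on $Q$. Then (\ref{eq:size}) holds for $Q$ and every $\eta>0$.
\end{corollary}
\begin{proof}
By compactness there is $r_0>0$ with $\V(\cdot,r_0)>v$ on $Q$. We claim that some $\eta_0>0$ has the following property. If $z\in Q$, $s\le\eta_0$, and $B(z,s)$ is $\eta_0s$-close to the $s$-ball about the vertex of a cone $\R^{n-2}\times C(W)$, then $\rho(z)\ge\eta_0s$.

Otherwise there are counterexamples $z_j,s_j$ for $\eta_0=1/j$. A subsequence of $(X,s_j^{-1}\dist,z_j)$ converges to a pointed space $(Y,y)$ with $\AVR(Y)\ge v$. The tangent cone of $Y$ at $y$ has the form $\R^{n-2}\times C(W)$. It is admissible, so $W$ is a circle. In particular this cone is orientable, and it has $\AVR\ge v$.

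Choose $t_j\in[1/j,1]$ tending to $0$ so slowly that $(X,(t_js_j)^{-1}\dist,z_j)$ converges to this cone. Proposition \ref{prop:loss} gives $\rho(z_j)/(t_js_j)\to\infty$. On the other hand $\rho(z_j)<s_j/j\le t_js_j$. This contradiction proves the claim.

Rescale the distance by $\eta_0^{-1}$. For $\eta\le\eta_0$, the claim then says that $Q\cap\{\rho<\eta_0r\}\subset S_{\eta,r}$. We conclude by (P6).
\end{proof}

\section{Proof of Theorem \ref{thm:cover}}\label{sec:proof}
We argue by induction on $n$. Admissible $\RCD(1,2)$ spaces are closed Alexandrov surfaces of curvature at least $1$ \cite{LS}. So $(*)_3$ follows from Perelman's stability theorem. For $n\ge4$, the spaces in $(*)_n$ have diameter at most $\pi$, and hence $\rho\le\pi$. So $(*)_n$ follows from Theorem \ref{thm:cover}(2) in dimension $n-1$. We may therefore use the results of Section \ref{sec:radius}.

\begin{proposition}\label{prop:none}
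There is no exceptional space.
\end{proposition}
\begin{proof}
Suppose that exceptional spaces exist, and let $v^*\in(0,1]$ be the supremum of their asymptotic volume ratios.

We first show that the supremum is attained. Take pointed exceptional spaces $(Y_j,y_j)$ with $\AVR(Y_j)\to v^*$. Scale each of them down so that $\rho(y_j)\le1$ and $(Y_j,y_j)$ is within $1/j$ of one of its orientable asymptotic cones. A subsequence converges to a space with $\AVR\ge v^*$. This limit is also a limit of orientable cones, so it is orientable. Since $\rho(y_j)$ stays bounded, the hypothesis on exceptional spaces in Proposition \ref{prop:loss} must fail for $v=v^*$. Hence there is an exceptional space $Y$ with $\AVR(Y)=v^*$.

A cone is isometric to all of its asymptotic cones, so $Y$ is not a cone. By (P2), $\Theta>v^*$ everywhere on $Y$. Given a compact $Q\subset Y$, lower semicontinuity allows us to choose $v$ with $v^*<v<\min_Q\Theta$. Corollary \ref{cor:size} then gives (\ref{eq:size}) for $Q$. By Proposition \ref{prop:rcd}, $\hat Y$ is an admissible $\RCD(0,n)$ space.

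Now apply Proposition \ref{prop:limit} to the rescalings $(Y,R_j^{-1}\dist_Y,y)$ with $R_j\to\infty$. It shows that every asymptotic cone of $Y$ is non-orientable. This contradicts the fact that $Y$ is exceptional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
By Proposition \ref{prop:none}, Corollary \ref{cor:size} applies to every compact subset of every admissible space. This proves (\ref{eq:size}), and Proposition \ref{prop:rcd} gives (1).

For (2), consider any subsequence along which $\rho(x_i)$ has a limit in $[0,\infty]$. If the limit is finite, we apply (1) and Proposition \ref{prop:limit}. If it is infinite, then $\rho(x)=\infty$ by Lemma \ref{lem:basic}. This proves (2).

Finally we apply (2) to rescalings about $x$. At the vertex of any tangent cone, $\rho$ equals $0$ if $\rho(x)=0$, and equals $\infty$ if $\rho(x)>0$. This is the characterization of $\A$ in (3). Admissible cones which split off $\R^{n-2}$ are orientable, so the dimension bound follows from (P3).
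\end{proof}

\section{Orbifold structure and stability in dimension three}\label{sec:three}
We use the following results of Bru\`e-Pigati-Semola.

\begin{theorem}[\cite{BPS}]\label{thm:BPS}
\begin{enumerate}
\item A non-collapsed $\RCD(K,3)$ space is a topological manifold without boundary if the cross-sections of all its tangent cones are homeomorphic to $\Sp^2$.
\item If such a manifold has $K=0$ and $\AVR>0$, it is homeomorphic to $\R^3$.
\item Let $M_i$ and $M$ be compact non-collapsed $\RCD(K,3)$ spaces which are closed topological manifolds. If $M_i\to M$, then for large $i$ there are homeomorphisms $h_i:M\to M_i$ converging to the identity.
\end{enumerate}
\end{theorem}
The convergence of $h_i$ in (3) comes from the uniform local contractibility proved in \cite{BPS}. By \cite{Pet}, it implies that the Gromov-Hausdorff approximations are close to homotopy equivalences with arbitrarily small control. These are close to homeomorphisms, by \cite{Jak} and the Poincar\'e conjecture \cite{MT}.

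\subsection{Involutions with isolated fixed points}
Besides triangulability and the Schoenflies and annulus theorems in dimension three, we need three classical facts.
\begin{enumerate}
\item[(T1)] The fixed point set of an involution of a closed ball, or of $\R^3$, is non-empty and connected. This is Smith's theorem; see \cite[Chapter III]{Bre}.
\item[(T2)] Let $V$ be a connected $3$-manifold, and let $N$ be a proper $\pi_1(V)$-invariant subgroup of $\pi_2(V)$. Then some class outside $N$ is represented by a covering map from $\Sp^2$ onto a two-sided embedded sphere or projective plane (\cite{Eps}, \cite[Chapter 4]{Hem}).
\item[(T3)] The quotient of $\Sp^2\times[0,1]$ by a free involution preserving each boundary component is homeomorphic to $\RP^2\times[0,1]$ \cite{Liv,Rub}.
\end{enumerate}
The next lemma is a local form of Livesay's theorem \cite{Liv}. By a \textit{tame ball} we mean a closed topological $3$-ball with bicollared boundary.

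\begin{lemma}\label{lem:involution}
Let $\iota$ be an involution of a $3$-manifold, with discrete fixed point set.
\begin{enumerate}
\item Every fixed point lies in the interior of arbitrarily small invariant tame balls.
\item Let $D$ be an invariant tame ball with no fixed point on $\partial D$. Then $D$ contains exactly one fixed point. The quotient $D/\iota$ is homeomorphic to the closed cone over $\partial D/\iota\cong\RP^2$, with that point as vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $p$ be a fixed point. Choose small neighborhoods $B',B$ of $p$, both homeomorphic to $\R^3$, such that $B'\cup\iota B'\subset B$ and $p$ is the only fixed point in $B$. Let $U$ be the component of $B'\cap\iota B'$ containing $p$, and put $V=(U\setminus\{p\})/\iota$. The degree about $p$ defines a non-zero homomorphism
\[
\pi_2(V)=\pi_2(U\setminus\{p\})\to H_2(B\setminus\{p\})=\mathbb Z .
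\]
Since $\iota$ preserves this degree up to sign, the kernel is $\pi_1(V)$-invariant. Apply (T2) to the kernel and lift the resulting surface. As $\RP^2$ does not embed in $\R^3$, we obtain a bicollared sphere $S\subset U\setminus\{p\}$ enclosing $p$, such that $\iota S=S$ or $\iota S\cap S=\emptyset$.

Let $D\subset B'$ be the ball bounded by $S$. Then $\iota D$ is the ball in $B$ bounded by $\iota S$, and it also contains $p$. If the two spheres were disjoint, one of $D,\iota D$ would be properly contained in the other. This is impossible because $\iota^2=\mathrm{id}$. Hence $\iota S=S$ and $\iota D=D$.

(2) By (T1) there is exactly one fixed point $p$ in $D$. By (1) we can choose invariant tame balls $D=D_0\supset D_1\supset\cdots$ shrinking to $p$, each in the interior of the preceding one. Each shell $D_j\setminus\operatorname{int}D_{j+1}$ is homeomorphic to $\Sp^2\times[0,1]$, and its quotient is $\RP^2\times[0,1]$ by (T3). Concatenating these products identifies $(D\setminus\{p\})/\iota$ with $\RP^2\times[0,\infty)$. Passing to one-point compactifications proves the assertion.
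\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}
\begin{proof}[Proof of (1)]
By \cite{LS}, the cross-sections of the tangent cones of an admissible $\RCD(K,3)$ space are homeomorphic to $\Sp^2$ or to $\RP^2$. By Theorem \ref{thm:cover}(3), they are all projective planes at points of $\A$, and all spheres at the other points. If $X$ is orientable, it is therefore a manifold by Theorem \ref{thm:BPS}(1).

Let $X$ be non-orientable. By Theorem \ref{thm:cover}(1) and the case just treated, $\hat X$ is a manifold. Hence $X\setminus\A$ is a manifold.

The closed set $\A$ is discrete. Indeed, suppose that $z_j\in\A\setminus\{x\}$ converge to $x$, and rescale by $\dist(x,z_j)^{-1}$. By Theorem \ref{thm:cover}(2), we obtain a tangent cone in which $\rho$ vanishes at a point at distance $1$ from the vertex. By dilation invariance, $\rho$ vanishes along a ray. This contradicts the dimension bound in Theorem \ref{thm:cover}(3), applied to the cone.

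Thus $\iota$ has a discrete fixed point set, and Lemma \ref{lem:involution} gives the required neighborhoods of the points of $\A$.
\end{proof}

\begin{proof}[Proof of (2)]
The limit $X$ is admissible by (P1). It suffices to show that, for each $\epsilon>0$, every subsequence has a further subsequence admitting homeomorphisms $X\to X_i$ within $\epsilon$ of the identity.

If $X$ is orientable, then $\rho\to\infty$ along the sequence by Theorem \ref{thm:cover}(2). The diameters are bounded, so $X_i$ is orientable for large $i$. All these spaces are then manifolds, and Theorem \ref{thm:BPS}(3) applies.

Assume now that $X$ is non-orientable. Then $\hat X_i\to\hat X$, together with the involutions and the projections. By Theorem \ref{thm:BPS}(3) there are homeomorphisms $h_i:\hat X\to\hat X_i$ converging to the identity. They need not commute with the involutions, so we use them only locally.

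\textit{Step 1: the manifold part.}
Write $\A_i$ for the set $\{\rho=0\}$ in $X_i$. Let $z\in X\setminus\A$ and $r=\rho(z)/8$. By Lemma \ref{lem:basic} and the convergence of $\rho$, the maps
\[
\pi_i\circ h_i\circ(\pi|_{B(\hat z,r)})^{-1}:B(z,r)\to X_i\setminus\A_i
\]
are open embeddings for large $i$, and they converge to the identity. By (P4), every open $U\Subset X\setminus\A$ admits open embeddings $\varphi_i:U\to X_i\setminus\A_i$ converging to the identity.

\textit{Step 2: the cone points.}
For each point $p$ of the finite set $\A$, choose neighborhoods $B'_p,B_p$ of $\hat p$, homeomorphic to $\R^3$, with
\[
\overline{B'_p}\cup\iota\overline{B'_p}\subset B_p,\qquad\operatorname{diam}B_p<\epsilon/2 .
\]
We take them so small that the sets $\pi(\overline{B_p})$ are pairwise disjoint and do not cover $X$. By Lemma \ref{lem:involution}, $p$ has a closed conical neighborhood $C_p$ with $\pi^{-1}(C_p)\subset B'_p$. After passing to a smaller subcone, its base $\Sigma_p\cong\RP^2$ is bicollared. The set $X':=X\setminus\bigcup_pC_p$ is then homeomorphic to $X\setminus\A$, so it is connected. We apply Step 1 to an open set $U$ containing $\overline{X'}$.

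Put $\Sigma_{p,i}=\varphi_i(\Sigma_p)$ and $S_{p,i}=\pi_i^{-1}(\Sigma_{p,i})$. For large $i$, the set $S_{p,i}$ lies in $h_i(B'_p)\cong\R^3$. It is a bicollared surface which doubly covers $\RP^2$, so it is a sphere. It bounds a tame ball $D_{p,i}\subset h_i(B'_p)$.

For large $i$, the balls $D_{p,i}$ and $\iota_iD_{p,i}$ both lie in $h_i(B_p)\cong\R^3$. They have the same boundary, and therefore coincide. By Lemma \ref{lem:involution}(2), $C_{p,i}:=\pi_i(D_{p,i})$ is a cone with base $\Sigma_{p,i}$, and it meets $\A_i$ only at its vertex. The set $C_{p,i}\setminus\Sigma_{p,i}$ is open in $X_i$. For large $i$ the cones $C_{p,i}$ are pairwise disjoint.

\textit{Step 3: assembling the map.}
The connected set $\varphi_i(X')$ misses every $\Sigma_{p,i}$. For large $i$ it contains a point outside all the $C_{p,i}$, namely the image of a fixed point of $X\setminus\bigcup_p\pi(\overline{B_p})$. Hence it is disjoint from all the $C_{p,i}$.

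Extend $\varphi_i|_{\overline{X'}}$ over each $C_p$ by coning the homeomorphism $\Sigma_p\to\Sigma_{p,i}$. This gives a continuous injection $\Phi_i:X\to X_i$. It maps $X\setminus\A$ into $X_i\setminus\A_i$, so it is open there by invariance of domain. It is open near $\A$ by construction. Since $X$ is compact and $X_i$ is connected, $\Phi_i$ is a homeomorphism. For large $i$ it is within $\epsilon$ of the identity, and we take $F_i=\Phi_i^{-1}$.
\end{proof}

\subsection{Global consequences}
\begin{proof}[Proof of Corollary \ref{cor:global}]
(1) This follows from (P1) and Theorem \ref{thm:three}(2).

For (2) and (3) we use the following observation. If an involution of $\Sp^3$ has a non-empty discrete fixed point set, then its quotient is the suspension of $\RP^2$, with the fixed points as vertices. Indeed, take a small invariant tame ball about a fixed point, and apply Lemma \ref{lem:involution}(2) to this ball and to the closure of its complement.

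(2) If $X$ is orientable, we apply Theorem \ref{thm:BPS}(2). Otherwise the same theorem gives $\hat X\cong\R^3$, and $\iota$ has exactly one fixed point by (T1). Extend $\iota$ to the one-point compactification. The observation shows that $X$ is the open cone over $\RP^2$.

(3) An $\RCD(2,3)$ manifold is compact and has finite fundamental group \cite{MW}. So an orientable $X$ is homeomorphic to a spherical space form, by Perelman's elliptization theorem \cite{MT}.

Let $X$ be non-orientable, and remove small open cones about the points of $\A$. The result is a compact non-orientable $3$-manifold $X_0$. Its orientation cover is $\hat X$ with finitely many balls removed, so $\pi_1(X_0)$ is finite. By a theorem of Epstein (\cite{Eps}, \cite[Chapter 9]{Hem}), a finite fundamental group of a compact non-orientable $3$-manifold has order two. Thus $\hat X$ is simply connected, and $\hat X\cong\Sp^3$. The involution $\iota$ reverses orientation, so it has a fixed point by the Lefschetz theorem. The observation now applies.

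(4) The cross-sections at a given point are admissible $\RCD(2,3)$ spaces of the same volume. They form a connected set in the Gromov-Hausdorff topology, since the tangent cones form the limit set of a continuous precompact curve of rescalings. By Theorem \ref{thm:three}(2), the homeomorphism type is locally constant on this set.
\end{proof}

\end{document}
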